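# Measure equivalence rigidity of rank one lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the isometry group of a negatively curved symmetric space of dimension at least 3. We prove that every countable group measure equivalent to a lattice in $G$ is, up to a finite kernel, a lattice in $G$. We also prove Mostow rigidity for arbitrary measurable couplings. No integrability is assumed: the main step shows that it is automatic. For closed manifolds of variable negative curvature, finite index rigidity extends to all measurable couplings.

## 1. Introduction

Lazarovich [L] and Lazarovich–Rahamim–Sisto [LRS] prove that in non-elementary hyperbolic groups, and in many relatively hyperbolic groups, isomorphic finite index subgroups have the same index. Their model is Mostow–Prasad rigidity, by which a lattice determines its covolume. An isomorphism between finite index subgroups is the simplest case of the following notion of Gromov.

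A *coupling* of countable groups $\Gamma,\Lambda$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$ with commuting free measure-preserving actions of $\Gamma$ and $\Lambda$, each with a fundamental domain of finite measure. Its *index* is $m(\Omega/\Gamma)/m(\Omega/\Lambda)$. If a coupling exists, the groups are *measure equivalent*.

Two lattices in a Lie group are coupled by that group. An isomorphism $\phi:H\to H'$ between finite index subgroups of $\Gamma$ gives the countable self-coupling $(\Gamma\times\Gamma)/\operatorname{graph}(\phi)$, of index $[\Gamma:H']/[\Gamma:H]$. So finite index rigidity and Mostow rigidity are statements about countable couplings. We ask whether they hold for all couplings.

### Previously known results

- Furman [F1], using Zimmer's cocycle superrigidity, proved measure equivalence rigidity for lattices in simple Lie groups of **higher rank**.
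- Bader, Furman and Sauer [BFS] proved it for real hyperbolic lattices in dimension at least 3, for **integrable** couplings only. They left the general case open.
- Fisher and Hitchman [FH] proved cocycle superrigidity for $\mathrm{Sp}(k,1)$ and $F_4^{-20}$ under an $L^2$ hypothesis.
- Gaboriau [Ga] showed that the index is determined whenever some $\ell^2$-Betti number is finite and nonzero. This excludes odd-dimensional hyperbolic manifolds.

### New results

Let $\mathbf H$ be a real, complex, quaternionic or octonionic hyperbolic space of real dimension at least 3. Let $G=\operatorname{Isom}(\mathbf H)$.

**Theorem A.** *A countable group $\Lambda$ is measure equivalent to a lattice in $G$ if and only if there is a homomorphism $\Lambda\to G$ with finite kernel whose image is a lattice.*

**Theorem B.** *Let $\Gamma_1,\Gamma_2<G$ be lattices, uniform or not, and let $\Omega$ be any coupling of them. There is an essentially unique measurable map $\Phi:\Omega\to G$ with*
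$$\Phi((\gamma_1,\gamma_2)\omega)=\gamma_1\Phi(\omega)\gamma_2^{-1}.$$
*The index of $\Omega$ is $\operatorname{covol}(\Gamma_1)/\operatorname{covol}(\Gamma_2)$.*

The hyperbolic plane must be excluded, since $\mathbb Z^2*\mathbb Z$ is measure equivalent to $F_2$. With [F1], Theorem A therefore settles measure equivalence rigidity for all noncompact simple Lie groups with finite centre.

**Theorem C.** *Let $M$ be a closed negatively curved manifold.*

1. *Every self-coupling of $\pi_1M$ has index 1.*
2. *Suppose $M$ is oriented and $b_1^{(2)}(\pi_1M)=0$. If $N$ is closed, oriented and negatively curved, and $\Omega$ couples $\pi_1M$ with $\pi_1N$, then $\dim M=\dim N$ and the index of $\Omega$ is the ratio $\|M\|/\|N\|$ of simplicial volumes.*

These theorems rest on the following. Integrability is defined in §2.

**Theorem D (automatic integrability).** *Let $\Gamma$ be the fundamental group of a closed oriented negatively curved manifold of dimension at least 3, with $b_1^{(2)}(\Gamma)=0$. Let $\Lambda$ be a hyperbolic group. Every coupling of $\Gamma$ with $\Lambda$ has a $\Lambda$-fundamental domain whose cocycle is integrable.*

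**Corollary E.** *Let $\Gamma$ be a lattice in $G^\circ$, or the fundamental group of a closed negatively curved manifold. For every free ergodic probability-preserving action $\Gamma\curvearrowright Z$, the factor $L^\infty(Z)\rtimes\Gamma$ has trivial fundamental group.*

To my knowledge, Theorem A and the existence of $\Phi$ were open for every rank one group, and even the index formula was open for hyperbolic 3-manifolds. I could not consult the literature, so attributions are from memory. These results strengthen the motivating case of [LRS]. They do not contain its theorem for general relatively hyperbolic groups.

### Method and credits

In [L, LRS], Mineyev's bicombing is pulled back to a 2-complex. Its defect is bounded on each triangle, and one-endedness disposes of the defect-free part.

We pull the bicombing back through a coupling, as in Monod–Shalom [MS]. The result need not be integrable, but its defect is. The vanishing of $H^2(\Gamma;L^1(\Omega))$ absorbs the defect, and $b_1^{(2)}=0$ replaces one-endedness. The Dress–Lang retraction onto the injective hull [La] then produces a new fundamental domain.

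The degree argument of §5 is modelled on [BFS]. Section 6 uses the barycentre method of Besson–Courtois–Gallot [BCG], which Boland–Connell adapted to foliations and Savini to cocycles, together with the barycentric simplices of Lafont–Schmidt. Section 7 follows [F1, BFS]. We give proofs of all these steps.

## 2. Notation and quoted results

Manifolds are connected, and invariant null sets are discarded freely.

Given a coupling, put $X=\Omega/\Lambda$. The group $\Gamma$ preserves its finite measure. Write $O_x\subset\Omega$ for the orbit corresponding to $x\in X$. A $\Lambda$-fundamental domain is the same as a measurable *section* $\sigma:X\to\Omega$. Its translates
$$\sigma_\gamma(x)=\gamma\sigma(\gamma^{-1}x)$$
are also sections. For $\omega\in O_x$, define $f_\omega:\Gamma\to\Lambda$ by $\sigma_g(x)=f_\omega(g)^{-1}\omega$. Then
$$f_{(\gamma,\lambda)\omega}(\gamma g)=\lambda f_\omega(g).\tag{2.1}$$
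Similarly, a $\Gamma$-fundamental domain gives maps $f'_\omega:\Lambda\to\Gamma$ with $f'_{(\gamma,\lambda)\omega}(\lambda l)=\gamma f'_\omega(l)$. The map $\iota(\omega)=f'_\omega(1)$ is $\Gamma$-equivariant.

Give $\Lambda$ a left-invariant word metric $d$. The section $\sigma$, or its cocycle, is *integrable* if
$$\int_X d(f_\omega(1),f_\omega(\gamma))\,dm<\infty\qquad\text{for every }\gamma\in\Gamma .$$
The integrand depends only on $\Lambda\omega$. By (2.1), the same then holds for any pair of elements of $\Gamma$.

Group cochains are homogeneous, with coboundary $\delta$. Besides textbook facts, we use the following.

**(Q1)** [Mi, Theorem 10]. The Cayley graph of a hyperbolic group carries equivariant antisymmetric real 1-chains $q(a,b)$ with $\partial q(a,b)=b-a$. For some constant $L$, each $q(a,b)$ is supported within distance $L$ of a geodesic $[a,b]$, and
$$\|q(a,b)+q(b,c)+q(c,a)\|_1\le L.$$

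**(Q2)** [Mi, Theorem 11]. If $\Gamma$ is hyperbolic and $V$ is an isometric Banach $\Gamma$-module, then $H_b^k(\Gamma;V)\to H^k(\Gamma;V)$ is onto for $k\ge2$.

**(Q3)** The $\ell^2$-Betti numbers of a closed manifold covered by $\mathbf H$ vanish outside the middle dimension [Bo]. For every coupling, $b_k^{(2)}(\Gamma)\,m(\Omega/\Lambda)=b_k^{(2)}(\Lambda)\,m(\Omega/\Gamma)$ [Ga].

**(Q4)** [Gr, IY]. In a complete simply connected manifold of curvature at most $-1$, straight $k$-simplices (iterated geodesic cones) have uniformly bounded $k$-volume for each $k\ge2$.

**(Q5)** [Z, §4.3]. A lattice $\Gamma<G$ acts amenably on $\partial\mathbf H$ with its Lebesgue class. Thus, if $\Gamma$ acts by linear isometries on a separable Banach space, every nonempty invariant weak\* compact convex subset of the dual receives a measurable equivariant map from $\partial\mathbf H$.

## 3. Two vanishing theorems

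Fix a coupling $\Omega$ of $\Gamma$ and $\Lambda$.

**Lemma 3.1.** *If $\Gamma=\pi_1M$, where $M$ is closed, oriented, negatively curved and of dimension $n\ge3$, then $H^2(\Gamma;L^1(\Omega))=0$.*

*Proof.* We may use real scalars. By Poincaré duality, it suffices to prove $H_k(\Gamma;L^1(\Omega))=0$ for all $k\ge1$, and then take $k=n-2$. For $\ell^1\Gamma$ coefficients, such vanishing goes back to Allcock–Gersten and Mineyev.

A bounded $k$-cocycle $c$ with values in $L^\infty(\Omega)$ has the equivariant primitive
$$c'(g_1,\dots,g_k)(\omega)=c(\iota(\omega),g_1,\dots,g_k)(\omega).$$
By (Q2), it follows that
$$H^k(\Gamma;L^\infty(\Omega))=0\qquad(k\ge2).\tag{3.1}$$

Triangulate $M$. The complex $C_*(\widetilde M)\otimes_\Gamma L^1(\Omega)$ consists of finite sums of copies of $L^1(\Omega)$. Its Banach dual is $\operatorname{Hom}_\Gamma(C_*(\widetilde M),L^\infty(\Omega))$. For $k\ge1$, (3.1) shows that the adjoint of $\partial_{k+1}$ has closed range. Hence so does $\partial_{k+1}$. By Hahn–Banach, it remains to show that every $k$-cocycle annihilates every $k$-cycle. For $k\ge2$ this follows from (3.1).

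Let $a$ be a 1-cocycle. For almost every $\omega$, write $a(\cdot)(\omega)=\delta F_\omega$, where $F_\omega$ is a real function on the vertices of $\widetilde M$. Fix a vertex $o$ and normalize by $F_\omega(\iota(\omega)o)=0$. Then $F_{\gamma\omega}(\gamma p)=F_\omega(p)$.

Truncating the values to $[-R,R]$ gives equivariant $L^\infty(\Omega)$-valued 0-cochains $F^R$. They satisfy $|\delta F^R|\le|a|$, and $\delta F^R\to a$ pointwise. For any 1-cycle $z$, dominated convergence gives $\langle a,z\rangle=\lim_R\langle\delta F^R,z\rangle=0$. ∎

For a function $u$ on $\Omega$, write $u_x=u|_{O_x}$ and $|u|(x)=\|u_x\|_2$. Define the $\Gamma$-module
$$\mathcal L=\{u:\Omega\to\mathbb C\text{ measurable}:\ |u|(x)<\infty\text{ for almost every }x\},$$
modulo null functions. No integrability over $X$ is required. It contains both $L^1(\Omega)$ and $L^2(\Omega)$.

**Lemma 3.2.** *If $\Gamma$ is finitely generated and nonamenable, and $b_1^{(2)}(\Gamma)=0$, then $H^1(\Gamma;\mathcal L)=0$.*

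*Proof.* We cut a cocycle down by projections of small codimension, in the spirit of Gaboriau and Peterson–Thom. Normalize $m(X)=1$, and let $T$ be a finite generating set.

*Step 1: square-integrable cocycles.* The representation $\mathcal H=L^2(\Omega)$ is a multiple of $\ell^2\Gamma$. Nonamenability gives
$$\|v\|^2\le C\sum_{t\in T}\|tv-v\|^2\tag{3.2}$$
on $\ell^2\Gamma$, hence on $\mathcal H$. Together with $b_1^{(2)}=0$, this gives $H^1(\Gamma;\ell^2\Gamma)=0$. Solving coordinatewise and summing (3.2), we see that every $\mathcal H$-valued cocycle is $\gamma\mapsto\gamma v-v$ for a unique $v\in\mathcal H$.

*Step 2: dimension.* The space $\mathcal H$ is a normal module over the tracial von Neumann algebra $\mathcal N=L^\infty(X)\rtimes\Gamma$. Indeed, partition a $\Gamma$-fundamental domain into countably many sets $Y_i$ that inject into $X$, with images $X_i$. Then
$$\mathcal H=\bigoplus_iL^2(\Gamma Y_i)\cong\bigoplus_iL^2(\mathcal N)1_{X_i}.$$
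If $\xi=1_E\xi$ with $E\subset X$, then $\dim_{\mathcal N}\overline{\mathcal N\xi}\le m(E)$. This holds because the support projection of the functional $\langle\,\cdot\,\xi,\xi\rangle$ is at most $1_E$.

*Step 3: cutting down.* Let $b:\Gamma\to\mathcal L$ satisfy $b(\gamma\gamma')=b(\gamma)+\gamma b(\gamma')$. Put $E_{t,k}=\{x:|b(t)|(x)>k\}$. Let $\mathcal K_k\subset\mathcal H$ be the closed submodule generated by the vectors
$$1_{E_{t,k}}\,b(t)/|b(t)|,\qquad t\in T.$$
These submodules decrease, and $\dim\mathcal K_k\le\sum_t m(E_{t,k})\to0$. So the projections $p_k$ onto $\mathcal K_k^\perp$ increase strongly to 1.

Since $p_k$ commutes with $L^\infty(X)$, it is a field of projections $p_k(x)$ on the spaces $\ell^2(O_x)$. These increase to 1 for almost every $x$. Thus $p_k$ acts fibrewise on $\mathcal L$, commuting with $\Gamma$.

By construction, $p_kb(t)$ vanishes over $E_{t,k}$, and its fibre norm is at most $k$ elsewhere. So $p_kb$ is an $\mathcal H$-valued cocycle, and
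$$p_kb(\gamma)=\gamma v_k-v_k$$
for a unique $v_k\in\mathcal H$. Uniqueness gives $p_jv_k=v_j$ for $j\le k$. In each fibre, therefore, the sequence $v_k$ has orthogonal increments and nondecreasing norm.

*Step 4: convergence.* We have $|\gamma v_k-v_k|\le|b(\gamma)|$ pointwise on $X$. Hence the set $X_\infty=\{x:|v_k|(x)\to\infty\}$ is invariant. Put
$$w_k=1_{X_\infty}\,v_k/\max(1,|v_k|).$$
Then $|w_k|\le1$, $|w_k|\to1_{X_\infty}$, and $|\gamma w_k-w_k|\to0$ pointwise. Dominated convergence and (3.2) give $m(X_\infty)=0$.

So $v_k$ converges in almost every fibre to some $v\in\mathcal L$, and $b(\gamma)=\gamma v-v$. ∎

## 4. Automatic integrability

Let $O$ be the vertex set of a countable connected hyperbolic graph. Fix $\delta_0$ such that
$$d(z,c)+d(a,b)\le\max\{d(z,a)+d(c,b),\ d(z,b)+d(c,a)\}+2\delta_0\tag{4.1}$$
for all vertices. Call $\varphi:O\to\mathbb R$ *admissible* if $\varphi(a)+\varphi(b)\ge d(a,b)$ for all $a,b$. Admissible functions are nonnegative.

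**Lemma 4.1** (Dress, Lang). *There is an operation $\varphi\mapsto\widehat\varphi$ on admissible functions, natural under isometries, such that*
$$\sup|\widehat\varphi_1-\widehat\varphi_2|\le\sup|\varphi_1-\varphi_2|,$$
*and such that $\widehat\varphi(z)\le2\delta_0+1$ for some vertex $z$.*

*Proof.* Put $\varphi^*(a)=\sup_b(d(a,b)-\varphi(b))$. Then $\varphi^*\le\varphi$ and $\varphi(a)+\varphi^*(b)\ge d(a,b)$. So the map $\varphi\mapsto(\varphi+\varphi^*)/2$ preserves admissibility, decreases functions, and is 1-Lipschitz for the supremum distance. Its iterates $\varphi_k$ decrease to an admissible function $g=\widehat\varphi$, and the Lipschitz bound passes to the limit.

We have $\varphi_k^*=2\varphi_{k+1}-\varphi_k\to g$ and $\varphi_k^*\le g^*\le g$. Hence $g=g^*$.

We can therefore choose $a,b$ with $g(a)+g(b)\le d(a,b)+1$. Let $z$ be the vertex of a geodesic $[a,b]$ with $d(a,z)=\min(\lfloor g(a)\rfloor,d(a,b))$. Then $d(a,z)\ge g(a)-1$ and $d(b,z)\ge g(b)-1$. By (4.1), every vertex $c$ satisfies
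$$d(z,c)\le\max\{d(c,b)-d(z,b),\ d(c,a)-d(z,a)\}+2\delta_0\le g(c)+2\delta_0+1.$$
Thus $g(z)=g^*(z)\le2\delta_0+1$. ∎

The construction uses only countable suprema and limits, so it preserves measurability in families.

### Proof of Theorem D

*Step 1: the bicombing detects distance.* Take $q$ from (Q1) on the Cayley graph of $(\Lambda,S)$, with edges indexed by $\Lambda\times S$.

For each integer $0\le j<d(a,b)$, the chain $q(a,b)$ has total flux 1 across the edges from the sphere of radius $j$ about $a$ to the next sphere. The edges that contribute lie within bounded distance of the $j$-th vertex of $[a,b]$, so their number is uniformly bounded. Hence there is $\varepsilon>0$ such that $q(a,b)$ always has at least $d(a,b)$ coefficients of modulus at least $3\varepsilon$.

For a square-summable function $u$ on the edges, put
$$\Theta(u)=\sum_e\max(|u(e)|-\varepsilon,0)<\infty.$$
Then
$$|\Theta(u)-\Theta(u')|\le\|u-u'\|_1,\tag{4.2}$$
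$$u-u'=q(a,b)\ \Longrightarrow\ \Theta(u)+\Theta(u')\ge\varepsilon\,d(a,b).\tag{4.3}$$

*Step 2: pulling back.* A point $\omega\in O_x$ identifies $\Lambda$ with $O_x$ by $l\mapsto l^{-1}\omega$. Different choices differ by left translations. So $O_x$ is canonically a copy of the Cayley graph, with chains $q(\omega,\omega')\in\ell^1(O_x\times S)$. The action of $\Gamma$ preserves all this structure.

Take any section $\sigma$ and define
$$\alpha(g_0,g_1)_x=q(\sigma_{g_0}(x),\sigma_{g_1}(x)).$$
This is a $\Gamma$-equivariant 1-cochain with values in $\mathcal L^S$. By (Q1), $\delta\alpha$ has $\ell^1$-norm at most $L$ in every fibre. Since $m(X)<\infty$, it is a 2-cocycle with values in $L^1(\Omega)^S$.

Lemma 3.1 gives an equivariant $L^1(\Omega)^S$-valued cochain $\beta$ with $\delta\beta=\delta\alpha$. Applying Lemma 3.2 to the cocycle $\alpha-\beta$, we obtain $v\in\mathcal L^S$ with
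$$\alpha(1,\gamma)=\beta(1,\gamma)+\gamma v-v.\tag{4.4}$$

*Step 3: a new section.* For $\omega\in O_x$, define
$$u^\omega=q(\omega,\sigma(x))-v_x,\qquad \varphi(\omega)=\frac{\Theta(u^\omega)+L}{\varepsilon}.$$
The difference $u^\omega-u^{\omega'}$ is within $L$ of $q(\omega,\omega')$ in $\ell^1$-norm. By (4.2) and (4.3), $\varphi$ is admissible on every $O_x$.

By (4.4),
$$\gamma u^{\gamma^{-1}\omega}-u^\omega=\big[q(\omega,\sigma_\gamma(x))-q(\omega,\sigma(x))-q(\sigma(x),\sigma_\gamma(x))\big]+\beta(1,\gamma)_x .$$
Consequently
$$\sup_{O_x}|\gamma\varphi-\varphi|\le R_\gamma(x):=\frac{L+\|\beta(1,\gamma)_x\|_1}{\varepsilon},$$
and $R_\gamma$ is integrable.

Apply Lemma 4.1 in each fibre. Since the fibres are countable, we can choose a measurable section $\sigma'$ with $\widehat\varphi(\sigma'(x))\le2\delta_0+1$. By naturality, $\widehat{\gamma\varphi}(\sigma'_\gamma(x))\le2\delta_0+1$. Therefore
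$$d(\sigma'(x),\sigma'_\gamma(x))\le\widehat\varphi(\sigma'(x))+\widehat\varphi(\sigma'_\gamma(x))\le4\delta_0+2+R_\gamma(x).$$
The left side is $d(f_\omega(1),f_\omega(\gamma))$ for the section $\sigma'$. So $\sigma'$ is integrable. ∎

## 5. The degree of a coupling

Let $M,N$ be closed oriented manifolds of curvature at most $-1$, with $n=\dim M\ge3$. Let $\Omega$ couple $\Gamma=\pi_1M$ with $\Lambda=\pi_1N$, and let $f_\omega$ come from an integrable section.

Write $C_k(\Lambda)=\mathbb R[\Lambda^{k+1}]$. Fix $o\in\widetilde N$. Let $\operatorname{str}$ be the equivariant chain map sending $(\lambda_0,\dots,\lambda_k)$ to the straight simplex on the points $\lambda_io$, which is a Lipschitz singular simplex. We use the same notation for $M$.

Choose an integral chain $z_M\in C_n(\Gamma)$ representing the fundamental class in the coinvariants, and similarly $z_N$. Thus $\partial z_M$ is a finite combination of chains $\gamma\rho-\rho$, with $\rho\in\Gamma^n$. Invariance of the measure on $X$ gives the following principle.

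**Cancellation.** *Suppose $e_\omega:\Gamma^n\to\mathbb R$ satisfies $e_{(\gamma,\lambda)\omega}(\gamma\rho)=e_\omega(\rho)$, and $\omega\mapsto e_\omega(\rho)$ is integrable on $X$ for each $\rho$. Then $\int_Xe_\omega(\partial z_M)\,dm=0$.*

**Proposition 5.1.** *We have $\dim N\ge n$. If $\dim N=n$, there is a partition of $\Omega$ into invariant sets $\Omega_j$, indexed by the **nonzero** integers, such that*
$$\int_{\Omega_j/\Lambda}c(f_\omega z_M)\,dm=j\;m(\Omega_j/\Gamma)\;c(z_N)\tag{5.1}$$
*for every bounded $\Lambda$-invariant real $n$-cocycle $c$.*

*Proof.* More generally, let $c_\omega:\Lambda^{n+1}\to\mathbb R$ be a uniformly bounded measurable family of cocycles with $c_{(\gamma,\lambda)\omega}(\lambda\tau)=c_\omega(\tau)$. Put
$$I(c)=\int_Xc_\omega(f_\omega z_M)\,dm.$$

*Step 1: a nonzero pairing.* By (Q4), $w(\tau)=\int_{\operatorname{str}\tau}\operatorname{vol}_{\widetilde M}$ is a bounded cocycle on $\Gamma$. For an invariant set $E\subset\Omega$, take $c^E_\omega=1_E(\omega)\,w\circ f'_\omega$.

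Write $p=f'_\omega f_\omega:\Gamma\to\Gamma$. The prism operator
$$\Pi_\omega(g_0,\dots,g_k)=\sum_i(-1)^i(g_0,\dots,g_i,p(g_i),\dots,p(g_k))$$
gives $w(pz_M)-w(z_M)=w(\Pi_\omega\partial z_M)$. Since $w$ is bounded, cancellation yields
$$I(c^E)=m(E/\Lambda)\operatorname{vol}(M).\tag{5.2}$$

*Step 2: passing to differential forms.* Choose an equivariant, locally finite, smooth partition of unity $(\chi_\lambda)_{\lambda\in\Lambda}$ on $\widetilde N$, with compact supports. For a Lipschitz $k$-simplex $s$, put
$$\psi(s)=\sum_{\lambda_0,\dots,\lambda_k}\Big(\int_s\chi_{\lambda_0}\,d\chi_{\lambda_1}\wedge\dots\wedge d\chi_{\lambda_k}\Big)(\lambda_0,\dots,\lambda_k).$$
Stokes' theorem and $\sum\chi_\lambda=1$ show that $\psi$ is an equivariant chain map preserving augmentation.

By cocompactness, $\|\psi(s)\|_1$ is at most a constant times the $k$-volume of $s$. Hence $\|\psi\operatorname{str}\tau\|_1$ is bounded in each degree other than 1, by (Q4). In degree 1 it is at most a constant times $\operatorname{diam}\tau$.

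Define inductively
$$T\tau=\lambda_0*(\tau-\psi\operatorname{str}\tau-T\partial\tau),$$
where $\lambda_0*$ prepends the first vertex of $\tau$. This is an equivariant chain homotopy with $\partial T+T\partial=1-\psi\operatorname{str}$. In degrees at most $n$, induction gives
$$\|T\tau\|_1\le C(1+\operatorname{diam}\tau).$$
**Because the section is integrable**, cancellation applies to $e_\omega=c_\omega\circ T\circ f_\omega$. We obtain
$$I(c)=\int_X\int_{\operatorname{str}f_\omega z_M}\eta_\omega\;dm,\qquad \eta_\omega=\sum c_\omega(\lambda_0,\dots,\lambda_n)\,\chi_{\lambda_0}\,d\chi_{\lambda_1}\wedge\dots\wedge d\chi_{\lambda_n}.\tag{5.3}$$
The forms $\eta_\omega$ are uniformly bounded and satisfy $\lambda^*\eta_{(\gamma,\lambda)\omega}=\eta_\omega$. If $\dim N<n$ they vanish, contradicting (5.2). Assume from now on that $\dim N=n$.

*Step 3: the degree.* Let $\mathcal F\subset\widetilde N$ be a relatively compact Borel fundamental domain. For $\rho\in\Gamma^{k+1}$ with $k\in\{n-1,n\}$, let $\nu^\rho_\omega$ be the $k$-volume measure of $\operatorname{str}f_\omega\rho$ on $\widetilde N$, counted with multiplicity. Unfolding the two fundamental domains in $\Omega$ gives
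$$\int_{\Omega/\Gamma}\sum_\gamma\nu_\omega^{\gamma\rho}(\mathcal F)\,dm=\int_\Omega\nu^\rho_\omega(\mathcal F)\,dm=\int_X\nu^\rho_\omega(\widetilde N)\,dm<\infty.\tag{5.4}$$
Finiteness follows from (Q4), since $k\ge2$. By equivariance, $\sum_\gamma\nu_\omega^{\gamma\rho}$ is locally finite for almost every $\omega$.

Let $k_\omega:\widetilde N\to\mathbb Z$ be the signed multiplicity of $\operatorname{str}f_\omega z_M$, given by the area formula. The multiplicity of $\operatorname{str}f_\omega(\gamma z_M)$ is $k_{\gamma^{-1}\omega}$. So
$$D_\omega=\sum_\gamma k_{\gamma^{-1}\omega}$$
is integer-valued and locally integrable. For a smooth compactly supported $(n-1)$-form $\xi$,
$$\int_{\widetilde N}D_\omega\,d\xi=\sum_\gamma\int_{\operatorname{str}f_\omega(\gamma\partial z_M)}\xi=0.$$
Indeed, the sum over individual faces converges absolutely by (5.4), and its terms cancel.

Therefore $D_\omega$ is almost everywhere equal to a constant integer $D(\omega)$. The function $D$ is $\Gamma\times\Lambda$-invariant. Unfolding (5.3) as in (5.4), we get
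$$I(c)=\int_\Omega\int_{\mathcal F}k_\omega\eta_\omega\;dm=\int_{\Omega/\Gamma}D(\omega)\int_{\mathcal F}\eta_\omega\;dm.\tag{5.5}$$

Put $\Omega_j=\{D=j\}$. Applying (5.2) and (5.5) with $E=\Omega_0$ shows that $\Omega_0$ is null.

Finally, suppose $c$ does not depend on $\omega$. Then $\eta$ descends to $N$, and $\int_N\eta=c(\psi\operatorname{str}z_N)=c(z_N)$. Applying (5.5) to $1_{\Omega_j}c$ gives (5.1). ∎

### Proof of Theorem C

(2) By (Q3), both groups have $b_1^{(2)}=0$, so neither manifold is a surface. Theorem D and Proposition 5.1 apply in both directions, and the dimensions agree.

The left side of (5.1) is the value on $[M]$ of a $\Gamma$-invariant cocycle of norm at most $m(\Omega_j/\Lambda)\|c\|_\infty$. Use $|j|\ge1$ and the duality between simplicial volume and bounded cohomology [Gr] to get
$$m(\Omega_j/\Gamma)\,\|N\|\le m(\Omega_j/\Lambda)\,\|M\|.$$
Sum over $j$. Symmetry gives the reverse inequality, and both simplicial volumes are positive by (Q4).

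(1) If $b_1^{(2)}>0$, use (Q3). Otherwise use (2), restricting both actions to the orientation subgroup if necessary. This restriction does not change the index. ∎

## 6. Rigidity of self-couplings

Normalize $\mathbf H$ to have maximal curvature $-1$, and let $n=\dim\mathbf H$. Put $r=0,1,3,7$ in the real, complex, quaternionic and octonionic cases, regarding spaces of constant curvature as real. Then $n\ge r+3$. Put $h=n-1+r$.

We recall the standard geometry. Let $b_\xi$ be the Busemann function of $\xi\in\partial\mathbf H$ vanishing at $o$. The visual probability measures satisfy
$$d\theta_y(\xi)=e^{-hb_\xi(y)}\,d\theta_o(\xi),$$
and this density is harmonic in $y$. For a unit vector $e$, the Jacobi operator, taken with positive sign, is $I-e\otimes e+3Q_e$, where $Q_e$ is an orthogonal projection of rank $r$. For $e=\nabla b_\xi$,
$$\nabla^2b_\xi=I-e\otimes e+Q_e.$$
The formula for the Jacobi operator shows that $Q_e$ is quadratic in $e$. Since $\mathbf H$ is Einstein, $\sum_iQ_{e_i}=rI$ for every orthonormal basis.

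### 6.1 The barycentre estimate

Let $\mu$ be a nonatomic probability measure on $\partial\mathbf H$. At a point of $\mathbf H$, put
$$P=\int\nabla b_\xi\otimes\nabla b_\xi\,d\mu,\qquad K=\int\nabla^2b_\xi\,d\mu\ \ge\ I-P>0.$$
The strictly convex function $\int b_\xi\,d\mu$ has asymptotic slope 1 along every ray. So it has a unique minimum point, the *barycentre* $\operatorname{bar}(\mu)$.

The next inequality is from [BCG], with the octonionic case repaired by Ruan. We include a uniform proof.

**Lemma 6.1.** *We have $\det(nP)\le\det(nK/h)^2$. Equality implies $P=I/n$ and $K=hI/n$.*

*Proof.* Let $t_i$ be the eigenvalues of $P$, with orthonormal eigenvectors $e_i$. They sum to 1, and we may assume they are positive.

We claim that $F=\prod_it_i(1-t_i)^{-(n-1)}$ is maximal exactly when all $t_i=1/n$. Fix the largest coordinate $t=t_1\ge1/n$, and maximize over the others.

Suppose the smallest of the others, $a$, is less than another, $b$. With $s=a+b$ fixed, $F$ is proportional to $ab/(1-s+ab)^{n-1}$. Its derivative in $ab$ is positive, because $1-s\ge(n-2)a>(n-2)ab$. So at a maximum $t_2=\dots=t_n$.

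Then $F$ is proportional to $t(n-2+t)^{-(n-1)^2}$, which is strictly decreasing on $[1/n,1)$. This proves the claim, that is,
$$\det\Big(\frac{n(I-P)}{n-1}\Big)^{n-1}\ge\det(nP),\tag{6.1}$$
with equality only for $P=I/n$.

We have $K=I-P+Q$, where $Q=\sum_it_iQ_{e_i}$. Suppose $r>0$, and let $(e'_j)$ be an orthonormal eigenbasis of $Q$. The matrix $\langle Q_{e_i}e'_j,e'_j\rangle/r$ is doubly stochastic. The arithmetic-geometric mean inequality therefore gives $\det(Q/r)\ge\det P$.

By concavity of $\log\det$, omitting the second factor if $r=0$,
$$\det\frac{nK}{h}\ge\det\Big(\frac{n(I-P)}{n-1}\Big)^{\frac{n-1}{h}}\det\Big(\frac{nQ}{r}\Big)^{\frac rh}\ge\det(nP)^{\frac{1+r}{h}}\ge\det(nP)^{\frac12}.$$
The last step uses $\det(nP)\le1$ and $n\ge r+3$. Equality forces equality in (6.1). Then $P=I/n$, and so $K=hI/n$. ∎

Let $(Z,\zeta)$ be a finite measure space, and let $\pi:Z\to\partial\mathbf H$ be measurable with $\pi_*\zeta$ nonatomic. On the unit sphere $\mathbb S$ of real $L^2(Z,\zeta)$, define
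$$\mathcal B(u)=\operatorname{bar}(\pi_*(u^2\zeta)).$$
This map is smooth by the implicit function theorem.

**Lemma 6.2.** *If a linear map $V:\mathbb R^n\to T_u\mathbb S$ has norm at most $h/(2\sqrt n)$, then $W=d\mathcal B\circ V$ satisfies $|\det W|\le1$. If equality holds, $W$ is an isometry.*

*Proof.* Differentiate the equation $\int\nabla b_{\pi(z)}\,u(z)^2\,d\zeta=0$, which holds at $\mathcal B(u)$. This gives $d\mathcal B=-2K^{-1}A$, where
$$Av=\int\nabla b_{\pi(z)}\,u(z)v(z)\,d\zeta,\qquad AA^*=P.$$
Thus $WW^*\le(h^2/n)K^{-1}PK^{-1}$. By Lemma 6.1, the right side has determinant at most 1, and it equals $I$ if that determinant is 1. Both assertions follow. ∎

### 6.2 The natural map of a coupling

Fix a torsion-free uniform lattice $\Gamma<G^\circ$, which exists by theorems of Borel and Selberg. Put $M=\Gamma\backslash\mathbf H$.

**Proposition 6.3.** *Every self-coupling $\Omega$ of $\Gamma$ has index 1 and admits a measurable map $\Phi:\Omega\to G$ with $\Phi((\gamma,\lambda)\omega)=\gamma\Phi(\omega)\lambda^{-1}$.*

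*Proof.* Write $\Lambda$ for the second copy of $\Gamma$. By (Q3), $b_1^{(2)}(\Gamma)=0$, so Theorem D provides an integrable section. It suffices to treat each non-null piece $\Omega_j$ of Proposition 5.1. Each piece is a self-coupling, and has index 1 by Theorem C. So assume
$$\Omega=\Omega_j,\qquad j\ne0,\qquad m(\Omega/\Gamma)=m(X)=1.$$

*Step 1: boundary measures.* The $\Lambda$-equivariant maps $\Omega\to\operatorname{Prob}(\partial\mathbf H)$ form a weak\* compact convex $\Gamma$-set in the dual of $L^1(X;C(\partial\mathbf H))$. By (Q5), there is a measurable map $\phi:\Omega\times\partial\mathbf H\to\operatorname{Prob}(\partial\mathbf H)$ with $\phi((\gamma,\lambda)\omega,\gamma\xi)=\lambda_*\phi(\omega,\xi)$. Define
$$\mu_{\omega,y}=\int\phi(\omega,\xi)\,d\theta_y(\xi).$$
Then $\mu_{(\gamma,\lambda)\omega,\gamma y}=\lambda_*\mu_{\omega,y}$.

We claim that these measures are nonatomic. For fixed $\omega$ they are mutually equivalent, with densities controlled by the Poisson kernel. Let $a_\omega(y)\in\ell^2(\partial\mathbf H)$ list the masses of the atoms. Each coordinate is harmonic in $y$.

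The function $y\mapsto\int_X\|a_\omega(y)\|^2\,dm$ is continuous and $\Gamma$-invariant, so it attains its maximum at some $y_0$. Averaging over the unit ball about $y_0$, the mean value property gives
$$\operatorname{Avg}_y\|a_\omega(y)-a_\omega(y_0)\|^2=\operatorname{Avg}_y\|a_\omega(y)\|^2-\|a_\omega(y_0)\|^2.$$
The integral over $X$ of the right side is at most 0. So for almost every $\omega$, the function $a_\omega$ is constant on that ball, and hence everywhere by analyticity.

The atomic part $\nu_\omega$ of $\mu_{\omega,y}$ is thus independent of $y$, and $\nu_{(\gamma,\lambda)\omega}=\lambda_*\nu_\omega$. Then $\int_{\Omega/\Gamma}\nu_\omega\,dm$ is a finite $\Lambda$-invariant measure on $\partial\mathbf H$. As $\Lambda$ is non-elementary, this measure is zero. The claim follows.

*Step 2: the natural map.* Define $B_\omega(y)=\operatorname{bar}(\mu_{\omega,y})$. Then
$$B_{(\gamma,\lambda)\omega}=\lambda B_\omega\gamma^{-1}.\tag{6.2}$$
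Take $Z=\partial\mathbf H\times\partial\mathbf H$ with the measure $\zeta=\int\delta_\xi\otimes\phi(\omega,\xi)\,d\theta_o(\xi)$, and let $\pi$ be the second projection. Then $B_\omega(y)=\mathcal B(u_y)$, where $u_y(\xi,\xi')=e^{-hb_\xi(y)/2}$.

For a tangent vector $e$ at $y$,
$$\|du_y(e)\|^2=\frac{h^2}{4}\int db_\xi(e)^2\,d\theta_y=\frac{h^2}{4n}|e|^2.$$
So $B_\omega$ is smooth, and Lemma 6.2 gives $|\operatorname{Jac}B_\omega|\le1$. Wherever equality holds, $dB_\omega$ is an isometry.

*Step 3: a bounded volume cocycle.* For $(\lambda_0,\dots,\lambda_k)$, define the *barycentric simplex*
$$\Delta^k\to\mathbf H,\qquad a\mapsto\operatorname{bar}\Big(\sum_i\frac{a_i^2}{|a|^2}\,\theta_{\lambda_io}\Big),$$
where $|a|$ is the Euclidean norm. These simplices define an equivariant augmentation-preserving chain map. It is therefore equivariantly chain homotopic to $\operatorname{str}$.

Let $c$ be the signed volume of barycentric $n$-simplices. It is an invariant cocycle with $c(z_M)=\operatorname{vol}(M)$. It is bounded by Lemma 6.2, applied to $Z=\bigsqcup_i(\partial\mathbf H,\theta_{\lambda_io})$, because $a\mapsto a/|a|$ has a fixed Lipschitz constant. Thus (5.1) gives
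$$\int_Xc(f_\omega z_M)\,dm=j\operatorname{vol}(M).\tag{6.3}$$

*Step 4: comparison.* For $\tau=(g_0,\dots,g_k)\in\Gamma^{k+1}$, define a prism $E_{\omega,\tau}:\Delta^k\times[0,\pi/2]\to\mathbf H$ by
$$E_{\omega,\tau}(a,t)=\operatorname{bar}\Big(\cos^2t\;\mu_{\omega,(\operatorname{str}\tau)(a)}+\sin^2t\sum_i\frac{a_i^2}{|a|^2}\,\theta_{f_\omega(g_i)o}\Big).$$
These prisms are equivariant and compatible with faces. They join $B_\omega\circ\operatorname{str}\tau$ to the barycentric simplex on $f_\omega\tau$.

Take the disjoint union of the measure spaces from Steps 2 and 3. Then $E_{\omega,\tau}$ is the composition of $\mathcal B$ with
$$(a,t)\mapsto\big(\cos t\;u_{(\operatorname{str}\tau)(a)},\ \sin t\;a/|a|\big).$$
The Lipschitz constant of this map is independent of $\omega$. By Lemma 6.2, for each $\rho\in\Gamma^n$, the number $e_\omega(\rho)=\int E_{\omega,\rho}^*\operatorname{vol}$ is bounded independently of $\omega$.

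Stokes' theorem gives
$$c(f_\omega z_M)-\int_{\operatorname{str}z_M}B_\omega^*\operatorname{vol}=\pm\,e_\omega(\partial z_M).$$
The function $J(y)=\int_X\operatorname{Jac}B_\omega(y)\,dm$ is continuous, and it is $\Gamma$-invariant by (6.2). Cancellation and (6.3) now give
$$\int_MJ\,d\!\operatorname{vol}=j\operatorname{vol}(M).$$
But $|J|\le1$ and $j$ is a nonzero integer. Hence $J\equiv j=\pm1$.

It follows that, for almost every $\omega$, we have $|\operatorname{Jac}B_\omega|=1$ almost everywhere, and therefore everywhere. By Step 2, $B_\omega$ is a local isometry of the complete simply connected manifold $\mathbf H$. So $B_\omega\in G$. Take $\Phi(\omega)=B_\omega^{-1}$. ∎

## 7. Proofs of Theorems A and B

Keep the uniform lattice $\Gamma$ from §6.2.

**Lemma 7.1.** *Suppose a lattice in $G$ acts on a finite measure space $W$, preserving the measure. If $F:W\to G$ is measurable and $F(\gamma w)=\gamma F(w)\gamma^{-1}$, then $F=1$ almost everywhere.*

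*Proof.* Let $\gamma$ be a loxodromic element of the lattice. By Poincaré recurrence, for almost every $w$, the sequence $\gamma^{-k}F(w)\gamma^k$, $k\ge0$, has a bounded subsequence. Along that subsequence, $d(F(w)\gamma^ko,\gamma^ko)$ is bounded. So $F(w)$ fixes the attracting point of $\gamma$. These countably many points are dense in $\partial\mathbf H$, hence $F(w)=1$. ∎

### Proof of Theorem A

Lattices in $G$ are mutually measure equivalent, and finite kernels do not affect measure equivalence. This proves the "if" direction.

For the converse, transitivity of measure equivalence gives a coupling $\Sigma$ of $\Gamma$ with $\Lambda$. Then $(\Sigma\times\Sigma)/\Lambda$ is a self-coupling of $\Gamma$. Proposition 6.3 gives $\Phi:\Sigma\times\Sigma\to G$, invariant under the diagonal action of $\Lambda$, with $\Phi(\gamma x,\gamma'y)=\gamma\Phi(x,y)\gamma'^{-1}$.

*The homomorphism.* Consider
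$$F(x,x',y,y')=\Phi(x,y)\Phi(x',y)^{-1}\Phi(x',y')\Phi(x,y')^{-1}.$$
It descends to the finite measure space $(\Sigma\times(\Sigma/\Gamma)^3)/\Lambda$. The action of $\Gamma$ on the first coordinate conjugates it. By Lemma 7.1, $F=1$.

Thus $\Phi(x,y)^{-1}\Phi(x,y')$ is essentially independent of $x$. By Fubini, for a generic $y_0$, the map $\Psi=\Phi(\cdot,y_0)$ is $\Gamma$-equivariant, and there is a measurable $a:\Sigma\to G$ with
$$\Phi(x,y)=\Psi(x)a(y)\quad\text{almost everywhere}.$$
Diagonal invariance gives $\Psi(\lambda x)^{-1}\Psi(x)=a(\lambda y)a(y)^{-1}$. Both sides must therefore equal a constant $\rho(\lambda)$. We obtain
$$\Psi((\gamma,\lambda)x)=\gamma\Psi(x)\rho(\lambda)^{-1},$$
and this identity shows that $\rho$ is a homomorphism.

*Finite kernel and discrete image.* The preimage under $\Psi$ of a fundamental domain for $\Gamma$ in $G$ is a $\Gamma$-fundamental domain in $\Sigma$. Since $\Gamma$ is uniform, preimages of compact sets have finite measure.

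Choose a compact $C_0\subset G$ and a positive measure subset $E\subset\Psi^{-1}(C_0)$ of a $\Lambda$-fundamental domain. For compact $C\subset G$, the sets $\lambda E$ with $\rho(\lambda)\in C$ are disjoint, have equal measure, and lie in $\Psi^{-1}(C_0C^{-1})$. So there are only finitely many such $\lambda$. Thus $\rho$ has finite kernel and discrete image.

*Finite covolume.* The map $\Psi$ induces a $\Gamma$-equivariant map $\Sigma/\Lambda\to G/\rho(\Lambda)$. Pushing forward gives a nonzero finite $\Gamma$-invariant measure on $G/\rho(\Lambda)$. Averaging its translates over $G/\Gamma$ gives a nonzero finite $G$-invariant measure. So $\rho(\Lambda)$ is a lattice. ∎

### Proof of Theorem B

Let $\Gamma_1\times\Gamma_2$ act on $G\times\Omega\times G$ by
$$(g,\omega,g')\mapsto(g\gamma_1^{-1},(\gamma_1,\gamma_2)\omega,g'\gamma_2^{-1}).$$
The quotient is a self-coupling of $\Gamma$, with the two copies acting by left multiplication on the outer factors. Its two fundamental domains have measures
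$$\operatorname{covol}(\Gamma)\,m(\Omega/\Gamma_1)\operatorname{covol}(\Gamma_2)\quad\text{and}\quad\operatorname{covol}(\Gamma_1)\,m(\Omega/\Gamma_2)\operatorname{covol}(\Gamma).$$
These are equal by Proposition 6.3, which proves the index formula.

Let $\Phi_0$ be the map provided by that proposition. Put $W=(\Gamma\backslash G)^2$. The expression $g^{-1}\Phi_0[g,\omega,g']\,g'$ defines a map $\Psi:W\times\Omega\to G$. Under $(\gamma_1,\gamma_2)$ it transforms as $\Psi\mapsto\gamma_1\Psi\gamma_2^{-1}$.

Apply Lemma 7.1 to $\Psi(w,\omega)\Psi(w',\omega)^{-1}$ on the finite measure $\Gamma_1$-space $(W\times W\times\Omega)/\Gamma_2$. It shows that $\Psi$ depends only on $\omega$. This is the required map $\Phi$.

If $\Phi'$ is another such map, Lemma 7.1 applied to $\Phi'\Phi^{-1}$ on $\Omega/\Gamma_2$ gives $\Phi'=\Phi$. ∎

### Proof of Corollary E

For non-elementary hyperbolic groups, and for lattices in connected rank one simple Lie groups with finite centre, Popa and Vaes [PV] prove that $L^\infty(Z)$ is the unique Cartan subalgebra of $L^\infty(Z)\rtimes\Gamma$ up to unitary conjugacy. So the fundamental group of the factor equals that of the orbit equivalence relation. Each element of the latter is the index of a self-coupling of $\Gamma$ [F2, §3]. By Theorem B or Theorem C, it equals 1. ∎
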